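\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ri}{{\rm i}}
\newcommand{\re}{{\rm e}}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\LtG}{{L^2(\Gamma)}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Sharp wavenumber-explicit error bounds for physical optics\\ on arbitrary convex obstacles}
\author{Claude}
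\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the worst-case accuracy of the physical-optics (Kirchhoff) approximation for
plane-wave scattering by convex obstacles in two and three dimensions. For every bounded convex
sound-soft obstacle and every incident direction, the relative $L^2$ error in the Neumann trace
is $O(k^{-1/2})$, up to a power of $\log k$, and the exponent $1/2$ cannot be improved. No
smoothness or curvature is assumed, and the constant depends only on the radii of two balls, one
inside the obstacle and one containing it. The same rate holds for absorbing impedance boundary
conditions. The main ingredient is a new bound on the exterior Dirichlet-to-Neumann map near
glancing.

Our motivation is that the Neumann trace is the unknown in the direct boundary-integral
formulation of the scattering problem. The result shows that, on any convex obstacle, this
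unknown can be approximated at high frequency with a number of degrees of freedom independent
of $k$.

\medskip\noindent\textbf{Keywords:} Helmholtz equation, high frequency, Kirchhoff approximation,
convex obstacle, Dirichlet-to-Neumann map, boundary integral equation.

\medskip\noindent\textbf{AMS Subject Classifications:} 35J05, 35P25, 65N38, 78A45
\end{abstract}

\section{Introduction}

\subsection{Statement of the main results}

Let $\Omega\subset\R^d$, $d=2,3$, be a bounded, non-empty, convex open set. After a translation
and a dilation,
\begin{equation}\label{eq:R}
\{|x|<1\}\subset\Omega\subset\{|x|<R\}
\end{equation}
for some $R\ge1$. Let $\Gamma:=\partial\Omega$ and $\Omega_+:=\R^d\setminus\overline\Omega$, and
let $n$ be the unit normal pointing into $\Omega_+$, which exists almost everywhere on $\Gamma$.
A solution of $\Delta w+k^2w=0$ is \emph{outgoing} if it satisfies the Sommerfeld radiation
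condition. Given a unit vector $a$, let $u^I(x):=\re^{\ri ka\cdot x}$.

\begin{definition}[The scattering problems]
The \emph{sound-soft total field} is the unique $u\in H^1_{\rm loc}(\overline{\Omega_+})$ such
that $u-u^I$ is an outgoing solution in $\Omega_+$ and $u=0$ on $\Gamma$. For
$\beta\in\mathbb C$ with $\Re\beta>0$, the \emph{impedance total field} $u_\beta$ is defined in
the same way, with the boundary condition $\partial_nu_\beta+\ri k\beta u_\beta=0$.
\end{definition}

\begin{definition}[Physical optics]
Let $c:=\max\{-a\cdot n,0\}$. The \emph{physical-optics approximations} to $\partial_nu$ and
$u_\beta|_\Gamma$ are $-2\ri kc\,u^I$ and $2c(c+\beta)^{-1}u^I$, respectively.
\end{definition}

That is, at an illuminated point one replaces the obstacle by its tangent half-space, and in the
shadow one replaces the field by zero. Our main result is the following.

\begin{theorem}[Error bounds for physical optics]\label{thm:main}
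There is an absolute constant $A$ such that the following hold for every convex open set
$\Omega$ satisfying \eqref{eq:R}, every unit vector $a$, and every $k\ge2$.

\noindent(a) With $C$ depending only on $R$,
\begin{equation}\label{eq:main}
\big\|\partial_nu+2\ri kc\,u^I\big\|_\LtG\le C\,k^{1/2}(\log k)^A .
\end{equation}
(b) With $C$ depending only on $R$ and $\beta$,
\begin{equation}\label{eq:imp}
\Big\|u_\beta-\frac{2c}{c+\beta}\,u^I\Big\|_\LtG\le C\,k^{-1/2}(\log k)^A .
\end{equation}
\end{theorem}

Let $|\Omega_a|$ be the measure of the projection of $\Omega$ onto $a^\perp$. Since
$\int_\Gamma c\rd s=|\Omega_a|$, the norm of $2\ri kc\,u^I$ is comparable to $k$. Thus
\eqref{eq:main} gives a relative error $O(k^{-1/2}(\log k)^A)$.

The norms are over all of $\Gamma$, including edges, vertices, the shadow boundary, and any faces
parallel to $a$. For polyhedra, the constants do not depend on the number of faces.

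\begin{remark}[Sharpness]
In \S\ref{sec:sharp} we show that the power of $k$ in \eqref{eq:main} is optimal, already for a
square or a cube. We have not tried to optimise $A$.
\end{remark}

\begin{remark}[Comparison to previous results]
When $\Gamma$ is $C^\infty$ with strictly positive curvature, Melrose and Taylor \cite{MeTa}
obtained a complete asymptotic expansion of $\partial_nu$. There the error in physical optics has
size $k^{2/3}$ on a band of width $k^{-1/3}$ about the shadow boundary, which contributes
$k^{1/2}$ to the $L^2$ norm. Theorem \ref{thm:main} says that, up to logarithms, no convex
obstacle is worse than a ball.

For convex polygons, \cite{ChLa,HeLaMe} bound the error pointwise in terms of
$\sup_{\Omega_+}|u|$. The bound proved for this supremum in \cite{HeLaMe} is
$O(k^{1/2}(\log k)^{1/2})$, and so these estimates miss \eqref{eq:main} by half a power of $k$.
Wang and Williams \cite{WaWi} justify geometric optics in the time domain for classes of smooth
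convex obstacles with higher-order grazing. Lakshtanov, Sleeman and Vainberg \cite{LSV} justify a
Kirchhoff approximation for one particular non-smooth obstacle. We know of no earlier proof of
the optimal exponent for general convex obstacles.
\end{remark}

\begin{remark}[Other dimensions and boundary conditions]
The proof of Theorem \ref{thm:graze} below uses $d\le3$. The sound-hard problem, $\beta=0$, is
not covered.
\end{remark}

\begin{corollary}[Approximation with $k$-independent dimension]\label{cor:approx}
Let $0<h\le1/2$, and let $V_h$ be the space of functions that are piecewise constant on a
partition of $\Gamma$ into measurable sets of diameter at most $h$. Then, for all $a$ and all
$k\ge1/h$,
\[
\inf_{V\in V_h}\|\partial_nu-Vu^I\|_\LtG\le C(R)\,k\,h^{1/2}|\log h|^A .
\]
\end{corollary}

\begin{corollary}[The extinction paradox]\label{cor:ext}
The total cross section
$\sigma_{\rm tot}:=\lim_{r\to\infty}\int_{|x|=r}|u-u^I|^2\rd s$ satisfies
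\[
\big|\sigma_{\rm tot}-2|\Omega_a|\big|\le C(R)\,k^{-1/2}(\log k)^A\qquad\text{for all }k\ge2 .
\]
\end{corollary}

For smooth, strictly convex obstacles the limit $2|\Omega_a|$ is due to Majda and Taylor
\cite{MaTa}. Frequency-averaged upper bounds for general obstacles are proved in \cite{LaVa}.

\begin{remark}[The idea behind Theorem \ref{thm:main}]
We split $\Gamma$ into zones where $|a\cdot n|$ is about $\theta$, for dyadic $\theta$. The
natural cells in such a zone have width $(k\theta)^{-1}$ across $a$ and length $(k\theta^2)^{-1}$
along $a$. Where $\Gamma$ is nearly flat on a cell, a superposition of beams solves the problem.
Convexity forces the total defect of flatness to be that of a set of area $(k\theta^2)^{-1}$.

The standard bound on the Dirichlet-to-Neumann map would turn this defect into an error
$k^{1/2}/\theta$, which is useless near glancing. The main step, Theorem \ref{thm:graze}, shows
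that on such data the map has size $k\theta$ rather than $k$. Every zone then contributes
$k^{1/2}$.
\end{remark}

\subsection{Motivation for proving Theorem \ref{thm:main}}

Let $S_k$ and $D_k'$ be the single-layer and adjoint-double-layer operators. The Neumann trace
solves
\begin{equation}\label{eq:bie}
\big(\tfrac12I+D_k'-\ri kS_k\big)\partial_nu=\partial_nu^I-\ri ku^I\quad\text{in }\LtG .
\end{equation}
The basic question about \eqref{eq:bie} is how many degrees of freedom are needed as
$k\to\infty$.
\begin{enumerate}
\item Galkowski and Spence \cite{GaSp} proved sharp $k$-explicit bounds on $S_k$ and $D'_k$ in
order to answer this question for piecewise polynomials; see \cite{GaMuSp}. It is now known that
$O(k^{d-1})$ degrees of freedom suffice for smooth nontrapping obstacles \cite{GaSp2}, and that
this can fail under trapping \cite{GaRaSp}.
\item To go below $k^{d-1}$ one builds the oscillation into the approximation space, as in
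\cite{AbNeZh,DoGrSm,ChLa} and the survey \cite{CGLS}. This requires $k$-explicit estimates on the
\emph{solution} of \eqref{eq:bie}, rather than on its operators.
\item In those works the estimates come from parametrices for smooth, strictly convex obstacles,
or from half-plane representations for polygons. Theorem \ref{thm:main} gives the leading term,
with a sharp remainder, under the sole assumption of convexity.
\end{enumerate}

\subsection{Discussion of the method in the context of earlier work}

Several ingredients of the proof are classical. The anisotropic scaling is that of the
Leontovich--Fock parabolic equation \cite{Fo}. Dyadic decomposition in the angle of incidence is
used by Smith and Sogge \cite{SmSo}, and superposition of beams goes back at least to \cite{Ra}.
The first multiplier in Lemma \ref{lem:local} is that of Morawetz and Ludwig \cite{MoLu} when
$p=1$. For other $p$ it is the time-harmonic form of the $r^p$ multipliers of Dafermos and
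Rodnianski \cite{DaRo}.

The new point is to use many such multipliers at once. Each piece of the data gets its own centre,
just inside the obstacle and just upstream of the piece. A further identity shows that the
resulting Neumann trace is concentrated near one incident ray. A counting argument for convex
functions shows that this concentration is exactly enough to sum the pieces.

\subsection{Outline of the paper}

Section \ref{sec:proof} contains the proofs of Theorem \ref{thm:main} and its corollaries.
Section \ref{sec:sharp} contains the lower bound.

\section{Proof of Theorem \ref{thm:main} and Corollaries \ref{cor:approx} and \ref{cor:ext}}
\label{sec:proof}

We fix notation in \S\ref{sec:not} and prove the geometric estimates in \S\ref{sec:geo}. The bound
on the Dirichlet-to-Neumann map is in \S\ref{sec:dtn}, and the approximate solution is
constructed in \S\ref{sec:beam}. These are combined in \S\ref{sec:end} and \S\ref{sec:cor}.

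\subsection{Preliminaries}\label{sec:not}

We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $R$ (and on $\beta$, where it
appears), and $X\sim Y$ if also $Y\lesssim X$. We take $a=e_d$ and write $x=(x',x_d)$.

\paragraph{The Dirichlet-to-Neumann map.}
For $g\in H^1(\Gamma)$, let $w$ be the outgoing solution in $\Omega_+$ with trace $g$, and let
$\Lambda_kg:=\partial_nw$. We use the following standard fact for Lipschitz boundaries
\cite{Ve,ToWe,CGLS}. The functions $w$ and $\nabla w$ have square-integrable non-tangential
maximal functions, and they converge non-tangentially almost everywhere to $g$ and
$\nabla_\Gamma g+(\Lambda_kg)n$. In particular $\Lambda_kg\in\LtG$. This fact justifies the
divergence theorem below: apply it outside $t\Omega$ and let $t\downarrow1$.

Since $\partial_nu=\ri kn_du^I-\Lambda_ku^I$, the bound \eqref{eq:main} is equivalent to
\begin{equation}\label{eq:goal}
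\big\|\Lambda_ku^I-\ri k|n_d|u^I\big\|_\LtG\lesssim k^{1/2}(\log k)^A .
\end{equation}

\paragraph{Anisotropic norms.}
For $0<\theta\le1$ let
\[
|x|_\theta:=|(x',\theta x_d)|,\qquad |\xi|_\theta^*:=|(\xi',\xi_d/\theta)|,\qquad
\ell=\ell_\theta:=(k\theta)^{-1}.
\]
Let $B_\theta(x,h)$ and $\dist_\theta$ denote open balls and distance for $|\cdot|_\theta$, and put
\[
\|\phi\|_\theta^2:=\int_\Gamma\Big(\ell^{-2}|\phi|^2+\big(|\nabla_\Gamma\phi|_\theta^*\big)^2\Big)\rd s .
\]
At points where $|n_d|\lesssim\theta$ we have $|n|^*_\theta\lesssim1$, so the projection
$\xi\mapsto\xi-(\xi\cdot n)n$ is bounded for $|\cdot|_\theta^*$. At almost all such points, a
function on $\R^d$ with Lipschitz constant $K$ for $|\cdot|_\theta$ therefore has surface gradient
$O(K)$ in $|\cdot|^*_\theta$.

\paragraph{The gauge.}
Let $\mu(x):=\inf\{t>0:x\in t\Omega\}=\max_{\xi\in\Omega^\circ}\xi\cdot x$, where $\Omega^\circ$
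is the polar body. Fix a measurable choice of subgradient $N(x)\in\partial\mu(x)$ on $\R^d$, with
$N(0):=N(a)$. Then $1/R\le|N|\le1$, and $n=N/|N|$ almost everywhere on $\Gamma$. We use this
formula to define $n$ on all of $\Gamma$. Convexity gives
\begin{equation}\label{eq:sub}
N(x)\cdot(y-x)\le\mu(y)-\mu(x)\le N(y)\cdot(y-x).
\end{equation}
If $x\in\Gamma$ then $\mu(x+4Ra)\ge3$, and so
\begin{equation}\label{eq:far}
N_d(x+4Ra)\ge1/(2R).
\end{equation}

\subsection{Geometric estimates for convex sets}\label{sec:geo}

Fix $\theta$, write $X:=(x',\theta x_d)$, and let
\[
m(X):=\max\{\xi\cdot x:\ \xi\in\Omega^\circ,\ |\xi_d|\le6\theta\}.
\]
This function is convex, homogeneous of degree one, and $7$-Lipschitz in $X$. It has two further
properties.
\begin{itemize}
\item[(m1)] If $|N_d(x)|\le6\theta$, then $m(X)=\mu(x)$ and
$(N'(x),N_d(x)/\theta)\in\partial m(X)$.
\item[(m2)] If $|N_d(x)|\ge6\theta$, then $\partial m(X)$ contains a vector with last component
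$\pm6$.
\end{itemize}
For (m2), move a maximiser $\xi$ towards $N(x)$ until $|\xi_d|=6\theta$. This does not decrease
$\xi\cdot x$.

Let $\nu_i$ be the non-negative measure $\partial_{X_i}^2m$.

\begin{lemma}\label{lem:mass}
Let $h,\rho\lesssim1$. Let $E$ be a Borel set on which $|X|\lesssim1$ and $|m-1|\lesssim h$. If
$E$ lies within distance $\rho$ of a line parallel to $e_i$, then $\nu_i(E)\lesssim h\rho^{d-2}$.
\end{lemma}

\begin{proof}
For $1\le s\le1+\rho$, the sets $sE$ lie in one cylinder of radius $O(\rho)$ with axis parallel to
$e_i$. Since $m$ is Lipschitz, this cylinder has $\nu_i$-measure $O(\rho^{d-1})$. If $X\in sE$
then $|m(X)-s|\lesssim h$. By homogeneity, $\nu_i(sE)=s^{d-1}\nu_i(E)$. Fubini's theorem now gives
\[
\rho\,\nu_i(E)\le\int_1^{1+\rho}\nu_i(sE)\rd s\lesssim h\rho^{d-1}.\qedhere
\]
\end{proof}

We measure the failure of flatness near $x$ by
\[
o_h(x):=\min\Big\{1,\ \sup_{y,z\in B_\theta(x,h)}|N(y)-N(z)|_\theta^*\Big\}.
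\]

\begin{lemma}[Total defect of flatness]\label{lem:osc}
If $0<h\le1$, then
$\displaystyle\int_{\Gamma\cap\{|N_d|\le5\theta\}}o_h\rd s\lesssim h/\theta$.
\end{lemma}

\begin{proof}
Let $\{x_j\}$ be a maximal subset of the region of integration that is $h$-separated for
$|\cdot|_\theta$. Surface area is monotone under inclusion of convex sets, so
$\Gamma\cap B_\theta(x_j,h)$ has measure $O(h^{d-1}/\theta)$.

Let $\delta_j$ be the diameter of the set of subgradients of $m$ on the Euclidean ball
$B(X_j,2h)$. Then $o_h\le\delta_j$ on $B_\theta(x_j,h)$. Indeed, this follows from (m1) if
$|N_d|\le6\theta$ on $B_\theta(x_j,2h)$, and otherwise $\delta_j\ge1$ by (m2).

A convex function $f$ satisfies
$\|\nabla f\|_{L^\infty(B(X,2h))}\lesssim h^{-d-1}\|f\|_{L^1(B(X,4h))}$ \cite[\S6.3]{EvGa}. Apply
this to $m$ minus a suitable affine function, and use the Poincar\'e inequality twice. Since
$|D^2m|\lesssim\sum_i\nu_i$, we obtain
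\[
\delta_j\lesssim h^{1-d}\sum_i\nu_i\big(B(X_j,4h)\big).
\]
These balls have bounded overlap, and $m(X_j)=1$. Lemma \ref{lem:mass} with $\rho\sim1$ gives
$\sum_j\delta_j\lesssim h^{2-d}$, and the result follows.
\end{proof}

\begin{lemma}[Counting lemma]\label{lem:count}
Let $h\le\rho\lesssim1$ and $p\in\R^{d-1}$. Let $x_1,\dots,x_J\in\Gamma$, with $O(1)$ of these
points in any ball $B_\theta(\cdot,h)$. Suppose that $|x_j'-p|\le\rho$, that
$|N_d(x_j)|\le5\theta$, and that there are points $z_j$ with $|z_j-x_j|_\theta\lesssim h$ and
$|N_d(z_j)|\ge6\theta$. Then $J\lesssim(\rho/h)^{d-2}$.
\end{lemma}

\begin{proof}
By (m1) and (m2), within distance $O(h)$ of $X_j$ there are two subgradients of $m$ whose last
components differ by at least $1$. Since $m$ is Lipschitz, the two subgradient inequalities give
\[
m(X+se_d)+m(X-se_d)-2m(X)\ge s-Ch\qquad\text{for }|X-X_j|\le h,\ s>0 .
\]
Take $s=2Ch$. The second derivative of $m$ along each segment $[X-se_d,X+se_d]$ then has mass at
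least $1/2$. Hence $\nu_d(B(X_j,C'h))\gtrsim h^{d-1}$. These balls have bounded overlap, so Lemma
\ref{lem:mass} gives $Jh^{d-1}\lesssim h\rho^{d-2}$.
\end{proof}

\subsection{The Dirichlet-to-Neumann map near glancing}\label{sec:dtn}

\begin{lemma}[Estimate for one piece]\label{lem:local}
Let $k\ge2$, $0<\theta\le1$, $(k\theta^2)^{-1}\lesssim L\lesssim1$, and $h:=\theta L$. Let
$y\in\Omega$ satisfy $(x-y)\cdot n(x)\gtrsim h$ on $\Gamma$, and put $r:=|x-y|$ and
$\omega:=(x-y)/r$. Let $\phi\in H^1(\Gamma)$, and suppose that
\[
r\sim L,\qquad|\omega-a|\lesssim\theta,\qquad|n_d|\lesssim\theta\qquad\text{on }\supp\phi .
\]
Then
\begin{equation}\label{eq:loc1}
\|\Lambda_k(\phi u^I)\|_\LtG\lesssim\|\phi\|_\theta .
\end{equation}
If $d=3$, then also
\begin{equation}\label{eq:loc2}
\int_\Gamma\frac{|x'-y'|}{h}\,|\Lambda_k(\phi u^I)|^2\rd s\lesssim(\log k)^2\|\phi\|_\theta^2 .
\end{equation}
\end{lemma}

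\begin{proof}
Let $w$ be the outgoing solution with trace $\phi u^I$. Put $\cN:=\|\phi\|_\theta^2$ and
\[
\Psi:=r^{(d-1)/2}\re^{-\ri kr}w,\quad{\rm d}V:=r^{1-d}{\rm d}x,\quad{\rm d}S:=r^{1-d}{\rm d}s,
\quad\dv_*Y:=r^{d-1}\dv(r^{1-d}Y).
\]
Then $\dv_*\omega=0$, and the Helmholtz equation becomes
\begin{equation}\label{eq:Psi}
\dv_*\nabla\Psi=-2\ri k\Psi_r-\frac{3-d}{4r^2}\Psi .
\end{equation}
As $r\to\infty$, $\Psi=O(1)$ and $\nabla\Psi=O(1/r)$, so none of the identities below has a
contribution from infinity. Note that $r\gtrsim h$ throughout $\Omega_+$.

On $\Gamma$ we have $\Psi=r^{(d-1)/2}\re^{\ri k(x_d-r)}\phi$. On $\supp\phi$ we have
$\omega\cdot n\sim\theta$ and $|\omega|_\theta\lesssim\theta$. We also have
$|\omega/r|_\theta^*\lesssim k\theta$, and $|a-\omega|^*_\theta\lesssim\theta$ because
$1-\omega_d=|a-\omega|^2/2$. Consequently
\begin{equation}\label{eq:data}
\int_\Gamma\Big(k^2\theta^2|\Psi|^2+(|\nabla_\Gamma\Psi|_\theta^*)^2
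+\theta^{-2}|\omega\cdot\nabla_\Gamma\Psi|^2\Big)\rd S\lesssim\cN .
\end{equation}

For a real vector field $Z$, let
$Q_Z:=2\Re\big((Z\cdot\nabla\overline\Psi)\nabla\Psi\big)-|\nabla\Psi|^2Z$. With repeated indices
summed,
\begin{equation}\label{eq:rellich}
\dv_*Q_Z=2\Re\big(Z\cdot\nabla\overline\Psi\,\dv_*\nabla\Psi\big)
+2\Re\big(\partial_iZ_l\,\partial_i\Psi\,\partial_l\overline\Psi\big)-(\dv_*Z)|\nabla\Psi|^2 .
\end{equation}

\emph{Step 1: radial multipliers.} Take $Z=r^p\omega$ with $0<p<2$. On $\Gamma$,
\[
Q_Z\cdot n=r^p\Big[(\omega\cdot n)\big(|\partial_n\Psi|^2-|\nabla_\Gamma\Psi|^2\big)
+2\Re\big(\omega\cdot\nabla_\Gamma\overline\Psi\,\partial_n\Psi\big)\Big].
\]
If $d=3$, then
$\dv_*Q_Z=r^{p-1}\big(p|\Psi_r|^2+(2-p)|\nabla\Psi-\Psi_r\omega|^2\big)$. The divergence theorem,
the Cauchy--Schwarz inequality, and \eqref{eq:data} give
\begin{equation}\label{eq:rp}
\min\{p,2-p\}\int_{\Omega_+}r^{p-1}|\nabla\Psi|^2\rd V
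+\int_\Gamma r^p(\omega\cdot n)|\partial_n\Psi|^2\rd S\lesssim\theta L^p\cN .
\end{equation}
If $d=2$, we take $p=1$ and use instead
\[
\dv_*\Big(Q_Z-\frac{|\Psi|^2}{4r}\omega\Big)
=\Big|\Psi_r-\frac{\Psi}{2r}\Big|^2+|\nabla\Psi-\Psi_r\omega|^2\ge0 .
\]
The extra boundary term is $O(\theta L^{-1}\|\phi\|_\LtG^2)=O(\theta L\cN)$. So the bound on the
boundary integral in \eqref{eq:rp} with $p=1$ holds in both dimensions.

Since $r\,\omega\cdot n\gtrsim\theta L$, it follows that
\begin{equation}\label{eq:bd}
\int_\Gamma|\partial_n\Psi|^2\rd S+\int_{\supp\phi}(|\nabla\Psi|^*_\theta)^2\rd S\lesssim\cN .
\end{equation}
This proves \eqref{eq:loc1}, because
$|\partial_nw|\lesssim r^{(1-d)/2}|\partial_n\Psi|+k\theta|\phi|$.

From now on $d=3$. Let $\delta:=1/(2\log k)$. Since $\theta^2\gtrsim1/k$ and $L\gtrsim1/k$, we
have $(L/r)^\delta\lesssim1$ in $\Omega_+$, and $(L/r)^\delta\sim1$ where in addition
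$r\lesssim1$. Taking $p=\delta$ and $p=2-\delta$ in \eqref{eq:rp}, we obtain
\begin{equation}\label{eq:bulk}
\int_{\Omega_+}\Big(\frac Lr\Big)^{\delta}|\nabla\Psi|^2\frac{{\rm d}V}{r}
+\int_{\Omega_+\cap\{r\lesssim1\}}\Big(1+\frac rL\Big)^2|\nabla\Psi|^2\frac{{\rm d}V}{r}
\lesssim\frac{\theta\cN}{\delta}.
\end{equation}

\emph{Step 2: the wave stays in a narrow cone.} Let
\[
\sigma:=(\theta^2+|\omega-a|^2)^{1/2},\quad\tau:=(L/r)^\delta\sigma^2,\quad
j:=\Im(\overline\Psi\nabla\Psi),\quad I^2:=k^2\int_{\Omega_+}\tau|\Psi|^2\frac{{\rm d}V}r .
\]
Then $I<\infty$, $\partial_r\tau=-\delta\tau/r$, and $|\nabla\tau|\lesssim(L/r)^\delta\sigma/r$.
By \eqref{eq:Psi}, $\dv_*(k|\Psi|^2\omega+j)=0$. Multiplying this by $k\tau$ and integrating, we
find
\[
\delta I^2=k\int_{\Omega_+}\nabla\tau\cdot j\rd V
+k\int_\Gamma\tau\big(k|\Psi|^2\omega+j\big)\cdot n\rd S
\lesssim I\Big(\frac{\theta\cN}\delta\Big)^{1/2}+\theta\cN .
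\]
Here we used \eqref{eq:data}, \eqref{eq:bd}, \eqref{eq:bulk}, and the fact that
$\tau\sim\theta^2$ on $\supp\phi$. Therefore
\begin{equation}\label{eq:I}
I^2\lesssim\delta^{-3}\theta\cN .
\end{equation}

\emph{Step 3: a transversal multiplier.} For a general $Z$, let $\alpha:=\dv_*Z$ and
$[\omega,Z]:=\partial_rZ-(Z\cdot\nabla)\omega$. The first term on the right of \eqref{eq:rellich}
equals
\[
4k\Im\big(\Psi_r\,Z\cdot\nabla\overline\Psi\big)
=-2k\big(\partial_r(j\cdot Z)-Z\cdot\nabla(j\cdot\omega)-j\cdot[\omega,Z]\big).
\]
Also $\dv_*\Re(\overline\Psi\nabla\Psi)=|\nabla\Psi|^2+2k\,j\cdot\omega$. Together these give
\begin{multline}\label{eq:id}
\dv_*\Big(Q_Z+2k\big((j\cdot Z)\omega-(j\cdot\omega)Z\big)+\alpha\Re(\overline\Psi\nabla\Psi)\Big)\\
=2\Re\big(\partial_iZ_l\,\partial_i\Psi\,\partial_l\overline\Psi\big)
+2k\,j\cdot[\omega,Z]+\nabla\alpha\cdot\Re(\overline\Psi\nabla\Psi).
\end{multline}

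Take $Z=r\sigma Y$, where $Y\in C_c^\infty(\R^3;\R^3)$ is fixed and $Y(x)=x$ for $|x|\le2R$. We
have $\partial_r(r\sigma)=\sigma$, $|\nabla(r\sigma)|\lesssim1$, and
$|\nabla^2(r\sigma)|\lesssim(r\sigma)^{-1}$. Since $\sigma^2\ge\theta^2\gtrsim(kL)^{-1}$,
\[
|\nabla Z|+|\alpha|\lesssim1,\qquad|[\omega,Z]|\lesssim\sigma,\qquad
|\nabla\alpha|\lesssim(r\sigma)^{-1}\lesssim k\sigma L/r .
\]
By \eqref{eq:bulk} and \eqref{eq:I}, the integral of the right-hand side of \eqref{eq:id} is
bounded by a multiple of
\[
L\int_{\Omega_+\cap\{r\lesssim1\}}\Big(\frac rL|\nabla\Psi|^2
+\Big(1+\frac rL\Big)k\sigma|\Psi||\nabla\Psi|\Big)\frac{{\rm d}V}r\lesssim\delta^{-2}h\cN .
\]

It remains to examine the normal component of the vector field in \eqref{eq:id}. On $\supp\phi$ we
have $|Z|\lesssim h$, $|\Psi_r|\lesssim\theta|\nabla\Psi|^*_\theta$, and $kh\theta\gtrsim1$. So
this component is
\[
O\big(h|\nabla\Psi|^2+hk\theta|\Psi||\nabla\Psi|^*_\theta\big)
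\]
there, and its integral is $O(h\cN)$. Off $\supp\phi$ it equals $(Z\cdot n)|\partial_n\Psi|^2$,
and $Z\cdot n\ge r\sigma\ge|x'-y'|$. This proves \eqref{eq:loc2} with the integral restricted to
$\Gamma\setminus\supp\phi$. On $\supp\phi$ we have $|x'-y'|\lesssim h$, and \eqref{eq:loc1}
applies.
\end{proof}

Taking $\theta=L=1$ and $y=0$ in \eqref{eq:loc1} recovers the classical bound (cf.\ \cite{MoLu})
\begin{equation}\label{eq:std}
\|\Lambda_kg\|_\LtG\lesssim\|\nabla_\Gamma g\|_\LtG+k\|g\|_\LtG .
\end{equation}
The next theorem gains a factor $\theta$ over \eqref{eq:std} for nearly glancing data.

\begin{theorem}[The Dirichlet-to-Neumann map near glancing]\label{thm:graze}
Let $k\ge2$, $0<\theta\le1$, and $\phi\in H^1(\Gamma)$. Suppose that $|N_d|\le5\theta$ on
$B_\theta(x,\ell)$ for every $x\in\supp\phi$. Then
\[
\|\Lambda_k(\phi u^I)\|_\LtG\lesssim(\log k)^2\,\|\phi\|_\theta .
\]
\end{theorem}

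\begin{proof}
By \eqref{eq:std}, we may assume that $\theta$ is smaller than any fixed constant depending on
$R$. Let $E$ be the closure of $\{|N_d|\ge6\theta\}$. By the hypothesis and \eqref{eq:far},
\[
\ell\le\dist_\theta(x,E)\le4R\theta\qquad\text{for }x\in\supp\phi .
\]

Take a Whitney partition of unity $\{\varphi_j\}$ on $\R^d\setminus E$ for the norm
$|\cdot|_\theta$. Thus there are dyadic numbers $h_j$ with
\[
\operatorname{diam}_\theta\supp\varphi_j\le h_j,\qquad
3h_j\le\dist_\theta(\supp\varphi_j,E)\lesssim h_j,\qquad|\nabla\varphi_j|_\theta^*\lesssim1/h_j .
\]
The supports have bounded overlap, and a ball of radius $h$ meets $O(1)$ of those with $h_j=h$.
Keep only those $j$ for which there is a point $x_j\in\supp\varphi_j\cap\supp\phi$. Then
$\ell\lesssim h_j\lesssim\theta$. So the $h_j$ take $O(\log k)$ values, and
\begin{equation}\label{eq:sumpieces}
\sum_j\|\varphi_j\phi\|_\theta^2\lesssim\|\phi\|_\theta^2 .
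\end{equation}

Let
\[
L_j:=h_j/\theta,\qquad y_j:=\frac{x_j-2L_ja}{1+13h_j}.
\]
The point $x_j-2L_ja$ is not in $E$, so \eqref{eq:sub} gives $\mu(x_j-2L_ja)\le1+12h_j$. Hence,
for every $x\in\Gamma$,
\[
(x-y_j)\cdot N(x)\ge1-\mu(y_j)\gtrsim h_j .
\]
On $\supp\varphi_j$ we have $|x'-y_j'|\lesssim h_j$. Since $\theta$ is small, we also have
$(x-y_j)_d\sim L_j$ there. Thus Lemma \ref{lem:local} applies to $\varphi_j\phi$. With
$f_j:=\Lambda_k(\varphi_j\phi u^I)$ and $\varpi_j(x):=(1+|x'-x_j'|/h_j)^{d-2}$, it gives
\begin{equation}\label{eq:piece}
\int_\Gamma\varpi_j|f_j|^2\rd s\lesssim(\log k)^2\|\varphi_j\phi\|_\theta^2 .
\end{equation}

Fix $x\in\Gamma$. By Lemma \ref{lem:count}, for $h\le\rho\lesssim1$ there are $O((\rho/h)^{d-2})$
indices with $h_j=h$ and $|x_j'-x'|\le\rho$. Summing over dyadic $h$ and $\rho$ gives
$\sum_j\varpi_j(x)^{-1}\lesssim(\log k)^2$. By the Cauchy--Schwarz inequality,
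\[
\Big|\sum_jf_j\Big|^2\lesssim(\log k)^2\sum_j\varpi_j|f_j|^2 .
\]
Now integrate, and use \eqref{eq:piece} and \eqref{eq:sumpieces}.
\end{proof}

\subsection{Construction of an approximate solution}\label{sec:beam}

In this subsection $k$ is large, depending on $R$, and $M:=(\log k)^3$. The notation $M^C$ means a
fixed absolute power of $M$. A quantity is \emph{negligible} if it is $O(k^{-s})$ for every $s$,
with constants depending only on $s$ and $R$.

Let $\theta_0$ be the largest dyadic number not exceeding $(kR)^{-1/2}$, and let $\theta$ range
over the $O(\log k)$ dyadic numbers in $[\theta_0,1/2]$. Then $\ell\lesssim k^{-1/2}$. We write
$o:=o_{M^3\ell}$.

\begin{lemma}[Partition into zones]\label{lem:part}
There are functions $\chi_\theta:\R^d\to[0,1]$ with $\sum_\theta\chi_\theta=1$ on $\Gamma$ such
that:
\begin{itemize}
\item[(i)] if $x\in\supp\chi_\theta$, then $|N_d|\le4\theta$ on $B_\theta(x,\ell)$, and
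$|N_d|>\theta$ at some point of $B_\theta(x,6\ell)$;
\item[(ii)] for every $x$, the Lipschitz constant of $\chi_\theta$ on $B_\theta(x,M^3\ell/2)$, for
the norm $|\cdot|_\theta$, is $O(o(x)/\ell)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\kappa$ be a non-increasing Lipschitz function equal to $1$ on $[0,4]$ and to $0$ on
$[5,\infty]$. Set
\[
\eta_\theta(x):=\int_1^2\kappa\Big(\ell_\theta^{-1}\dist_\theta\big(x,\{|N_d|>s\theta\}\big)\Big)\rd s,
\qquad\chi_\theta:=\eta_\theta-\eta_{2\theta}.
\]
Then $0\le\eta_{2\theta}\le\eta_\theta\le1$. We have $\eta_1=0$ because $|N|\le1$. We have
$\eta_{\theta_0}=1$ on $\Gamma$ by \eqref{eq:far}, because $4R\theta_0\le4\ell_{\theta_0}$. So the
$\chi_\theta$ sum to $1$ on $\Gamma$.

If $\chi_\theta(x)\ne0$, then $\eta_\theta(x)>0$ and $\eta_{2\theta}(x)<1$. The first inequality
gives $\dist_\theta(x,\{|N_d|>\theta\})\le5\ell$. The second gives
$\dist_{2\theta}(x,\{|N_d|>4\theta\})\ge2\ell$. Since $|\cdot|_{2\theta}\le2|\cdot|_\theta$, this
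proves (i).

The integrand defining $\eta_\theta$ has Lipschitz constant $O(1/\ell)$. It is constant on
$B_\theta(x,M^3\ell/2)$ unless $s\theta$ lies between the infimum and the supremum of $|N_d|$ on
$B_\theta(x,M^3\ell)$. Such $s$ have measure at most $o(x)$. The same argument applies to
$\eta_{2\theta}$, and (ii) follows.
\end{proof}

\paragraph{Beams.}
Fix a function $b$ on $\R^{d-1}$ of Gevrey class $2$, supported in $\{|\xi|\le1/100\}$, with
$b(0)=1$. Fix $\zeta\in C^\infty(\R)$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$.
Write $\hat z:=(z',\theta z_d)/\ell$ and $q(\xi):=\theta^{-2}(1-\sqrt{1-\theta^2|\xi|^2})$, and
define
\begin{gather*}
\cP(\hat z):=(2\pi)^{1-d}\int\re^{\ri(\xi\cdot\hat z'-q(\xi)\hat z_d)}b(\xi)\rd\xi,\\
\cB(z):=\ell^{1-d}\re^{\ri kz_d}\cP(\hat z),\qquad\cB_1(z):=\zeta(\hat z_d/M)\,\cB(z).
\end{gather*}
The function $\cB$ is a superposition of plane waves of wavenumber $k$, and so it solves the
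Helmholtz equation in $\R^d$.

\begin{lemma}[Properties of the beams]\label{lem:beam}
The following hold uniformly in $\theta$.
\begin{itemize}
\item[(i)] Each derivative of $\cP$ is bounded, and is $O(\exp(-c_0|\hat z|^{1/2}))$ in the region
$|\hat z'|\ge|\hat z_d|/20$, for some $c_0>0$.
\item[(ii)] If $g\in\R^{d-1}$ and $|g|\le2/\theta$, then for all $z$,
\[
\int_{\R^{d-1}}\re^{\ri kg\cdot p}\,\cB\big(z-(p,g\cdot p)\big)\rd p=\re^{\ri kz_d}.
\]
\item[(iii)] There is a smooth function $\cB_+$ such that $\cB_+-\cB_1$ is negligible in
$C^1(\R^d)$, and $\cB_+$ is an outgoing solution outside
\[
\Sigma:=\{z:\ -2M\le\hat z_d\le-M,\ |\hat z'|\le M/8\}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
On $\{|\xi|\le1/50\}$ the function $q$ is analytic, uniformly in $\theta$, and
$|\nabla q|\le1/40$.

(i) Boundedness is clear. In the stated region the phase is $|\hat z'|(\xi\cdot e-sq(\xi))$, with
$|e|=1$ and $|s|\le20$. The bracket has derivative at least $1/2$ in the direction $e$, so it can
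be used as a coordinate. Analytic changes of variable preserve the Gevrey class, and here they
range over a compact family. Finally, the Fourier transform of a compactly supported function of
Gevrey class $2$ decays like $\exp(-c_0|\cdot|^{1/2})$.

(ii) After the substitution $p=\ell\hat p$, the integral equals
\[
\re^{\ri kz_d}(2\pi)^{1-d}\iint\re^{-\ri\hat p\cdot(\xi-\theta q(\xi)g)}\,
\re^{\ri(\xi\cdot\hat z'-q(\xi)\hat z_d)}b(\xi)\rd\xi\rd\hat p .
\]
The derivative of the map $\xi\mapsto\xi-\theta q(\xi)g$ is within $1/20$ of the identity. So this
map is a diffeomorphism from $\{|\xi|<1/50\}$ onto its image. It fixes $0$ and has Jacobian $1$
there. Changing variables and using Fourier inversion gives the claim.

(iii) Let $f:=(\Delta+k^2)\cB_1$, and let $\Phi_k$ be the outgoing fundamental solution of
$-\Delta-k^2$. The function $f$ is Schwartz and is supported in $\{-2M\le\hat z_d\le-M\}$. We
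claim that $\cB_1=-\Phi_k*f$. Take the Fourier transform in $z'$, at a frequency $\xi$ with
$|\xi|<k$, and let $\lambda:=(k^2-|\xi|^2)^{1/2}$. Then $\cB_1$ becomes a multiple of
$\zeta(\hat z_d/M)\re^{\ri\lambda z_d}$, which is outgoing in $z_d$. The function $\Phi_k$ becomes
the outgoing Green's function $\ri\re^{\ri\lambda|z_d|}/(2\lambda)$. This proves the claim.

Let $\zeta_1$ be a smooth cutoff in $\hat z'/M$, equal to $1$ for $|\hat z'|\le M/10$ and to $0$
for $|\hat z'|\ge M/8$. By (i), every Schwartz seminorm of $(1-\zeta_1)f$ is negligible. So we can
take $\cB_+:=-\Phi_k*(\zeta_1f)$.
\end{proof}

We launch beams from the set $G$ of points of the zone near which $\Gamma$ is almost flat. Let
\begin{align*}
G&:=\{y\in\Gamma\cap\supp\chi_\theta:\ o_{M^2\ell}(y)\le1/M\},\\
U&:=\{x\in\Gamma:\ x\in\supp\chi_\theta\ \text{ or }\ \dist_\theta(x,G)\le M^2\ell/2\}.
\end{align*}
By Lemma \ref{lem:part}(i), $\theta/2\le|N_d|\le5\theta$ on $B_\theta(y,M^2\ell)$ for $y\in G$.
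Hence
\begin{equation}\label{eq:U}
|N_d|\le5\theta\ \text{ on }B_\theta(x,\ell)\quad\text{and}\quad
\sup_{B_\theta(x,M^2\ell)}|N_d|>\theta\qquad\text{for all }x\in U .
\end{equation}
Since $\ell\theta=1/k$ and $o\le1$, Lemma \ref{lem:osc} gives
\begin{equation}\label{eq:oL2}
\int_U\ell^{-2}o^2\rd s\lesssim\ell^{-2}\,M^3\ell/\theta=M^3k .
\end{equation}

\begin{lemma}[Approximate solution in one zone]\label{lem:para}
Let $F$ be a function on $[-5R,5R]$ whose supremum and Lipschitz constant are $O(1)$, and let
$H:=\chi_\theta F(n_d/\theta)$ on $\Gamma$. There is an outgoing solution $W=Pu^I$ in a
neighbourhood of $\overline{\Omega_+}$ such that $P$ and $\nabla P$ are negligible on
$\Gamma\cap\{\dist_\theta(\cdot,G)\ge M^2\ell/4\}$, and, up to a negligible term,
\begin{equation}\label{eq:para}
|P-H|+\ell\,\big|\nabla P-\ri k(|n_d|-n_d)Hn\big|_\theta^*\lesssim M^Co\qquad\text{on }U .
\end{equation}
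\end{lemma}

\begin{proof}
Let $\cR_nz:=z-2(z\cdot n)n$ if $n_d<0$, and let $\cR_n$ be the identity if $n_d>0$. Then
$\cR_na=a+(|n_d|-n_d)n$. When $|n_d|\lesssim\theta$, we have $|\cR_nz|_\theta\sim|z|_\theta$.
Define
\[
W(x):=\int_GH(y)\,\re^{\ri ky_d}\,\cB_+\big(\cR_{n(y)}(x-y)\big)\,|n_d(y)|\rd s(y).
\]

\emph{Step 1: the sources lie inside $\Omega$.} Let $y\in G$, $n=n(y)$, and $t=\cR_nz$. For either
sign of $n_d$,
\begin{equation}\label{eq:zn}
\big|z\cdot n-|n_d|t_d\big|\le|t'|,\qquad\text{and}\qquad|n_d|\ge\theta/2 .
\end{equation}
If $t\in\Sigma$, then $z\cdot n\le-M\ell/4$ and $|z|_\theta\lesssim M\ell$. By \eqref{eq:sub} and
the definition of $G$,
\[
\mu(y+z)\le1+N(y)\cdot z+|z|_\theta/M\le1-M\ell/(4R)+O(\ell)\le1-\ell .
\]
So $W$ is an outgoing solution in $\{\mu>1-\ell\}$.

\emph{Step 2: localisation and a crude bound.} Up to a negligible error in $C^1$, we may replace
$\cB_+$ by $\cB_1$. If $x\in\Gamma$ and $z=x-y$, then $z\cdot n(y)\le0$ by convexity. By
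\eqref{eq:zn}, this gives $\hat t_d\le2|\hat t'|$. On the support of $\cB_1$ we also have
$\hat t_d\ge-2M$. So Lemma \ref{lem:beam}(i) shows that the contribution of $y$ to $P(x)$ and
$\nabla P(x)$ is negligible unless $|\hat t|\le3M$, and in that case
$|x-y|_\theta\lesssim M\ell$. This proves the first assertion.

Let $K(z,n):=\ell^{d-1}\re^{-\ri kz_d}\cB_1(\cR_nz)$. Up to a negligible error in $C^1$,
\begin{equation}\label{eq:P}
P(x)=\ell^{1-d}\int_GH(y)\,K\big(x-y,n(y)\big)\,|n_d(y)|\rd s(y).
\end{equation}
Put $\hat n:=(n',n_d/\theta)$. If $n_d<0$, then
\[
\widehat{\cR_nz}=\hat z-2(\hat z\cdot\hat n)(\hat n',\theta^2\hat n_d),\qquad
k\big((\cR_nz)_d-z_d\big)=-2\hat n_d\,(\hat z\cdot\hat n).
\]
So, for each fixed sign of $n_d$, $K$ is a smooth function of $(\hat z,\hat n)$. For bounded
$\hat n$, its derivatives of order at most two are $O((1+|\hat z|)^2)$.

Moreover $|n_d|\rd s={\rm d}y'$, and the projection $y\mapsto y'$ is at most two-to-one on $G$.
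Hence $|P|+\ell|\nabla P|^*_\theta\lesssim M^C$ on $\Gamma$. This proves \eqref{eq:para} at points
where $o(x)>1/M$.

\emph{Step 3: comparison with the tangent plane.} Let $x\in U$ with $o(x)\le1/M$. By
\eqref{eq:U}, on $B_\theta(x,M^3\ell)$ the function $N_d$ has constant sign and
$\theta/2\le|N_d|\le6\theta$. So $\mu$ is strictly monotone in the direction $a$ on this ball, and
$\Gamma$ is a graph over the variable $y'$ there. Every point of $\Gamma\cap\supp\chi_\theta$ in
$B_\theta(x,M^3\ell/2)$ belongs to $G$.

Let $g:=-n'(x)/n_d(x)$, so that $|g|\le2/\theta$. For $|p|\le M^2\ell$, consider the point
$y^0:=x+(p,g\cdot p)$ of the tangent plane. By \eqref{eq:sub}, $|\mu(y^0)-1|\le3M^2\ell\,o(x)$.
Hence there is $y\in\Gamma$ with $y'=x'+p$ and $|y-y^0|_\theta\le6M^2\ell\,o(x)$. For this $y$, the
definition of $o$ and Lemma \ref{lem:part}(ii) give
\[
|n(y)-n(x)|_\theta^*\lesssim o(x),\qquad|H(y)-H(x)|\lesssim M^2o(x).
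\]

By Step 2, only these points $y$ contribute to \eqref{eq:P} and to its gradient at $x$, up to a
negligible error. Replace $y$, $n(y)$, $H(y)$ by $y^0$, $n(x)$, $H(x)$. By the bounds on $K$, this
changes $P(x)$ by $O(M^Co(x))$, and it changes $\ell\nabla P(x)$ by $O(M^Co(x))$ in
$|\cdot|^*_\theta$.

The vectors $z=-(p,g\cdot p)$ satisfy $\cR_{n(x)}z=z$ and $|\hat z_d|\le2|\hat z'|$. By Lemma
\ref{lem:beam}(i), we may therefore replace $\cB_1$ by $\cB$ and integrate over all
$p\in\R^{d-1}$, with negligible error. By Lemma \ref{lem:beam}(ii), the resulting function of the
evaluation point $\tilde x$ is exactly
\[
H(x)\exp\big(\ri k(\cR_{n(x)}a-a)\cdot(\tilde x-x)\big).
\]
At $\tilde x=x$, its value is $H$ and its gradient is $\ri k(|n_d|-n_d)Hn$. This proves
\eqref{eq:para}.
\end{proof}

We have $\partial_nW=(\ri kn_dP+\partial_nP)u^I$, and $k|n_d|\lesssim1/\ell$ on $U$. So Lemma
\ref{lem:para} and \eqref{eq:oL2} give
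\begin{equation}\label{eq:W}
k\theta\,\|W-Hu^I\|_\LtG+\big\|\partial_nW-\ri k|n_d|Hu^I\big\|_\LtG\lesssim M^Ck^{1/2}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:end}

\begin{proof}[Proof of Part (a)]
For bounded $k$, \eqref{eq:goal} follows from \eqref{eq:std}. Let $k$ be large, fix $\theta$, and
apply Lemma \ref{lem:para} with $F=1$.

Let $\psi$ be a cutoff equal to $1$ where $\dist_\theta(\cdot,G)\le M^2\ell/4$ and to $0$ where
$\dist_\theta(\cdot,G)\ge M^2\ell/2$, with Lipschitz constant $O(1/\ell)$. Then $(1-\psi)P$ is
negligible in $H^1(\Gamma)$. The function $\phi:=\chi_\theta-\psi P$ on $\Gamma$ is supported in
$U$, so by \eqref{eq:U} it satisfies the hypothesis of Theorem \ref{thm:graze}.

The vector subtracted from $\nabla P$ in \eqref{eq:para} is normal to $\Gamma$. Therefore
\eqref{eq:para} bounds $\ell|\nabla_\Gamma P|^*_\theta$ by $M^Co$. Together with Lemma
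\ref{lem:part}(ii) and \eqref{eq:oL2}, this gives $\|\phi\|_\theta\lesssim M^Ck^{1/2}$. Now
\[
\Lambda_k(\chi_\theta u^I)=\partial_nW+\Lambda_k(\phi u^I)-\Lambda_k\big((1-\psi)Pu^I\big).
\]
Apply \eqref{eq:W}, Theorem \ref{thm:graze}, and \eqref{eq:std} to the three terms, respectively.
This gives
\[
\big\|\Lambda_k(\chi_\theta u^I)-\ri k|n_d|\chi_\theta u^I\big\|_\LtG\lesssim M^Ck^{1/2}.
\]
Summing over the $O(\log k)$ values of $\theta$ proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Part (b)]
By Green's identity, every outgoing solution $w$ satisfies
\begin{equation}\label{eq:flux}
\Im\int_\Gamma\overline w\,\partial_nw\rd s=k\lim_{r\to\infty}\int_{|x|=r}|w|^2\rd s\ge0 .
\end{equation}
Hence, if $\partial_nw\in\LtG$,
\begin{equation}\label{eq:energy}
k\,\Re\beta\,\|w\|_\LtG\le\|\partial_nw+\ri k\beta w\|_\LtG .
\end{equation}
Taking $w=u_\beta-u^I$ proves \eqref{eq:imp} for bounded $k$.

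For large $k$, write $2c/(c+\beta)=T(n_d)$, where $T$ is Lipschitz on $\R$ and $T(0)=0$. Let
$W_\theta$ be given by Lemma \ref{lem:para} with $F(t)=T(\theta t)/\theta$, and let
$W:=\sum_\theta\theta W_\theta$. By \eqref{eq:W},
\[
k\|W-T(n_d)u^I\|_\LtG+\big\|\partial_nW-\ri k|n_d|T(n_d)u^I\big\|_\LtG\lesssim M^Ck^{1/2}.
\]
We have $(|n_d|+\beta)T(n_d)=2c$, and $u=0$ on $\Gamma$. So Part (a) gives
\[
\|(\partial_n+\ri k\beta)(u+W)\|_\LtG\lesssim M^Ck^{1/2}.
\]
Applying \eqref{eq:energy} to the outgoing solution $u_\beta-u-W$ gives
$\|u_\beta-W\|_\LtG\lesssim M^Ck^{-1/2}$, and \eqref{eq:imp} follows.
\end{proof}

\subsection{Proof of Corollaries \ref{cor:approx} and \ref{cor:ext}}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:approx}]
Let $c_h\in V_h$ be the piecewise mean of $c$. With $\theta=1$ we have $|c-c_h|\lesssim o_{2h}$,
so Lemma \ref{lem:osc} gives $\|c-c_h\|_\LtG\lesssim h^{1/2}$. Take $V=-2\ri kc_h$ and use
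\eqref{eq:main}. The result follows because $k^{-1/2}(\log k)^A\lesssim h^{1/2}|\log h|^A$ for
$k\ge1/h$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ext}]
By \eqref{eq:flux}, $\sigma_{\rm tot}=k^{-1}\Im\int_\Gamma\overline{u^I}\,\Lambda_ku^I\rd s$. Now
use \eqref{eq:goal} and $\int_\Gamma|n_d|\rd s=2|\Omega_a|$.
\end{proof}

\section{Sharpness of the bound in Theorem \ref{thm:main}(a)}\label{sec:sharp}

We use the bound
\begin{equation}\label{eq:Sk}
\|S_k\|_{\LtG\to\LtG}\le C(\Gamma)\,k^{-1/2}\log k,\qquad k\ge2,
\end{equation}
which holds for every piecewise smooth Lipschitz boundary \cite[Theorem 1.2]{GaSm}; see also
\cite{GaSp}.

\begin{lemma}[Lower bound for a square or cube]
Let $\Omega=(0,1)^d$ and $a=e_d$. There are $C_0,k_0>0$ such that
\[
\big\|\partial_nu+2\ri kc\,u^I\big\|_\LtG\ge C_0\,k^{1/2}/\log k\qquad\text{for all }k\ge k_0 .
\]
\end{lemma}

\begin{proof}
Let $v:=-2\ri kc\,u^I$. This function equals $-2\ri k$ on the face $\{x_d=0\}$ and vanishes
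elsewhere. Fix $x$ in the relative interior of the face $\{x_1=0\}$. We claim that
\begin{equation}\label{eq:half}
S_kv(x)-\tfrac12u^I(x)\to0\qquad\text{as }k\to\infty .
\end{equation}

If $d=3$, use polar coordinates about $x'$ in the illuminated face. Let $\rho(\varphi)$ be the
distance from $x'$ to the boundary of that face in the direction $\varphi$. Integrating in the
radial variable gives
\[
S_kv(x)=\frac12\re^{\ri kx_3}
-\frac1{2\pi}\int_{-\pi/2}^{\pi/2}\re^{\ri k\sqrt{\rho(\varphi)^2+x_3^2}}\rd\varphi .
\]
The function $\rho$ is piecewise analytic and nowhere locally constant, so the integral tends to
zero.

If $d=2$, then
\[
S_kv(x)=\frac k2\int_0^1H_0^{(1)}\Big(k\sqrt{s^2+x_2^2}\Big)\rd s .
\]
Insert $H_0^{(1)}(t)=(2/(\pi t))^{1/2}\re^{\ri(t-\pi/4)}+O(t^{-3/2})$. The only stationary point is
the endpoint $s=0$, and it contributes $\frac12\re^{\ri kx_2}$. This proves \eqref{eq:half}.

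Green's representation formula gives $S_k\partial_nu=u^I$ on $\Gamma$. By \eqref{eq:half} and
Fatou's lemma,
\[
\liminf_{k\to\infty}\|S_k(\partial_nu-v)\|_\LtG\ge\tfrac12 .
\]
The result now follows from \eqref{eq:Sk}.
\end{proof}

\end{document}
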